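\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{remintro}{Remark}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\oF}{\overline{\mathcal{F}}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\hX}{\widehat{X}}
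\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Van}{Van}

\title{A global Torelli theorem for log hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define polarized log hyperk\"ahler varieties by transporting Beauville's definition to semistable log orbifolds. We prove that their period map to a toroidal compactification is \'etale, surjective, and injective up to inseparability. It follows that, in every dimension, deformation type and degree, each sufficiently fine toroidal compactification is the coarse moduli space of an intrinsically defined functor. This includes $K3$ surfaces, and it involves no choice of divisor, no closure and no normalization. We also obtain a Kulikov--Persson--Pinkham theorem for hyperk\"ahler manifolds over bases of any dimension.
\end{abstract}

\maketitle

\section*{Introduction}
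The Torelli theorem describes the moduli of polarized $K3$ surfaces, and more generally of polarized hyperk\"ahler manifolds, by an arithmetic quotient $\cF=\Gamma\backslash\cD$. This quotient has toroidal compactifications $\oF^\Sigma$, but their construction does not say which geometric objects the boundary classifies. For abelian varieties the question has two answers. Alexeev \cite{Al} related one toroidal compactification to stable pairs, and Kajiwara--Kato--Nakayama \cite{KKN} showed that toroidal compactifications classify log abelian varieties.

For $K3$ surfaces, Laza \cite{La} worked out the stable pair compactification of the space of degree two pairs, and asked whether a toroidal compactification of $\cF$ itself could be modular. After the degree two case \cite{AET}, Alexeev--Engel \cite{AE} proved in every degree that the rational curve divisor gives a stable pair compactification with semitoroidal normalization. This answer depends on a divisor, its boundary objects are singled out by being limits, and it matches the period space only after normalization. The logarithmic approach of Friedman--Scattone \cite{FS}, Kawamata--Namikawa \cite{KN} and Olsson \cite{Ol} is free of these drawbacks. However, it deals with normal crossing surfaces, whose monodromy cones are rays, so it gives charts only along the divisorial strata of the boundary. We know of no published treatment of either approach for general hyperk\"ahler manifolds.

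In this paper we carry out the logarithmic approach along the whole boundary and in all dimensions. A \emph{log hyperk\"ahler variety} is a projective semistable log orbifold, with any number of smoothing parameters, which is simply connected in the logarithmic sense and whose space of log $2$-forms is spanned by a symplectic form (Def.~\ref{deflhk}). Smoothability is not assumed. In dimension two the orbifold structure is trivial, and one gets multiparameter versions of Kulikov surfaces.

Fix a deformation type, a polarization class and a neat level group $\Gamma$. For a fan $\Sigma$ and a fine saturated (fs) log analytic space $S$, let $\cM_\Sigma(S)$ be the groupoid of families of polarized log hyperk\"ahler varieties over $S$ with level structure, whose local monodromy cones lie in cones of $\Sigma$ (Def.~\ref{deffunctor}).

\begin{mainthm}
There is a period map $p:\cM_\Sigma\to\oF^\Sigma$ with the following properties.
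\begin{itemize}
\item[i)] (Local Torelli) The map $p$ is \'etale. That is, let $(S,s)$ be an fs log germ and $X_s\in\cM_\Sigma(s)$. Every morphism $(S,s)\to\oF^\Sigma$ extending $p(X_s)$ is the period map of an extension of $X_s$, which is unique up to a unique isomorphism of extensions.
\item[ii)] (Surjectivity) There is a fan $\Sigma_0$ such that, for every refinement $\Sigma$ of $\Sigma_0$, each point of $\oF^\Sigma$ has a neighborhood $U$ and a finite Kummer cover $U'\to U$ which is the period map of a family over $U'$.
\item[iii)] (Global Torelli) Two objects over the standard log point have the same period if and only if they are central fibers of two families over a disc which, after a finite base change, are isomorphic over the punctured disc. The isomorphism can be taken bimeromorphic on the total spaces.
\item[iv)] (Moduli) For every refinement $\Sigma$ of $\Sigma_0$, the space $\oF^\Sigma$ is the coarse moduli space of $\cM_\Sigma$: every morphism from $\cM_\Sigma$ to a Hausdorff complex space factors uniquely through $p$.
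\end{itemize}
\end{mainthm}

\begin{maincor}
Let $D$ be a normal crossing divisor in a complex manifold $S$, and let $X^\circ\to S\setminus D$ be a smooth projective family of hyperk\"ahler manifolds. Locally on $S$ there is a toroidal modification, each point of which has a neighborhood with a finite Kummer cover over which $X^\circ$ extends to a family of log hyperk\"ahler varieties.
\end{maincor}

\begin{remintro}
The theorem has the same shape as the Torelli theorem of Huybrechts and Verbitsky for marked hyperk\"ahler manifolds. As there, flops make the functor non-separated, and the period space is its separated quotient. We do not claim that $\oF^\Sigma$ carries a global universal family, and we do not compute $\Sigma_0$. Some fineness assumption is needed in ii), already for $K3$ surfaces (Rem.~\ref{remfine}).
\end{remintro}

The main difficulty is ii). The minimal model program gives only dlt models, and the families we need are in general not projective over the base. We therefore first restrict to a slice transverse to a boundary stratum along which the Picard lattice does not jump. A singularity of a $\bQ$-factorial dlt model over this slice would produce a nonzero vanishing cycle (Thm.~\ref{thmsmooth}). Such a cycle would be a Hodge class orthogonal to all Hodge classes, which is impossible. Part i) then spreads the model out from the slice.

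The deformation theory builds on Friedman \cite{Fr}, on \cite{KN}, and on the log Bogomolov--Tian--Todorov theorems \cite{CLM,FFR,FP}. Engel \cite{En} applied these to varieties with our local equations and studied multiparameter Kulikov models of $K3$ surfaces. Unobstructedness is thus known in the absence of stabilizers, and we include a short proof covering orbifolds. Semistable degenerations with a log symplectic form were introduced by Nagai \cite{Na} and studied by Harder \cite{Ha}. See \cite{ST,HHZ} for degenerations of particular hyperk\"ahler families, and Koll\'ar--Laza--Sacc\`a--Voisin \cite{KLSV} for dlt models over a disc. The smoothness criterion is modeled on Namikawa's theorem that $\bQ$-factorial terminal symplectic varieties deform locally trivially \cite{Nam}. The flat map used in \S\ref{ssflat} is akin to the multi-Rees constructions of \cite{BL}.

\subsection*{Organization}
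Section \ref{secreview} reviews the period space, and Section \ref{seclog} introduces our objects. Section \ref{secdef} treats their deformations and proves i). Section \ref{secsmooth} contains the smoothness criterion, which Section \ref{secexist} uses to prove ii). The remaining statements are proved in Section \ref{seccompare}.

\section{Review of the toroidal compactifications of $\cF$}\label{secreview}

\subsection{The period space}
Fix a lattice $(\Lambda,q)$, a connected component $\fM$ of the moduli space of $\Lambda$-marked hyperk\"ahler manifolds of dimension $2n$, and $h\in\Lambda$ with $q(h)>0$. Let $Q\subset\bP(\Lambda_\bC)$ be the quadric $q=0$. Let $\cD$ be the component of $\{\sigma\in Q\cap h^\perp: q(\sigma,\bar\sigma)>0\}$ over which $h$ lies in the positive cone. The isometries preserving $h$ and $\fM$ form an arithmetic group. We fix a neat subgroup $\Gamma$ of finite index and put $\cF=\Gamma\backslash\cD$.

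\begin{theorem}[Huybrechts, Verbitsky, Markman; see \cite{Hu,Ve,Ma}]\label{thmclassical}
Every point of $\cD$ is the period of a projective member of $\fM$ on which $h$ is nef. If two such members have the same period and $h$ is ample on one of them, they are isomorphic as marked manifolds.
\end{theorem}

For an isotropic class $\psi$, the Fujiki relation gives
\begin{equation}\label{eqfujiki}
\textstyle\int\psi^n\alpha\beta^{n-1}=c\,q(\psi,\alpha)\,q(\psi,\beta)^{n-1},\qquad c\neq0 .
\end{equation}

\subsection{Nilpotent orbits}
Let $N_1,\dots,N_r$ be commuting rational nilpotent elements of $\mathfrak{so}(h^\perp)$ and $\psi\in Q\cap h^\perp$. The set $\cN=\exp(\sum\bC N_j)\psi$ is a \emph{nilpotent orbit} if $\exp(\sum\ell_jN_j)\psi\in\cD$ whenever all $\operatorname{Im}\ell_j\gg0$. By the Siegel domain description of $\cD$ \cite{AMRT}, $\exp(\ell N_j)$ then maps $\cD$ into itself for $\operatorname{Im}\ell\ge0$. So the condition is open in $\psi$, with a locally uniform bound on $\operatorname{Im}\ell_j$. We put $\Pic(\cN)=\Lambda_\bQ\cap\cN^\perp$.

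\begin{lemma}\label{lempic}
For very general $\sigma\in\cN$ we have $\Pic(\cN)=\Lambda_\bQ\cap\sigma^\perp$. This space is nondegenerate and is killed by every $N_j$.
\end{lemma}
\begin{proof}
The first claim holds because $\Lambda_\bQ$ is countable. Taking $\sigma\in\cD$ shows that $\Pic(\cN)$ is the orthogonal sum of $\bQ h$ and a negative definite space. On the latter $N_j$ is skew and nilpotent, hence zero.
\end{proof}

\subsection{The boundary}
A \emph{fan} means a $\Gamma$-admissible rational polyhedral decomposition. Smooth projective fans are cofinal, and any rational subdivision of a cone can be refined by a fan \cite{AMRT}. We give $\oF^\Sigma$ its divisorial log structure. A \emph{Kummer cover} is a finite cover given in toric charts by passing to a sublattice of finite index.

\begin{theorem}[{Kato--Usui \cite[Thm.~B]{KU}}]\label{thmku}
The space $\oF^\Sigma$ represents polarized log Hodge structures of the type of $\cD$, with $\Gamma$-level structure, whose local monodromy cones lie in cones of $\Sigma$.
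\end{theorem}

If $\Sigma$ is smooth, there are local coordinates $(t_1,\dots,t_r,u)$ on $\oF^\Sigma$ in which the boundary is $t_1\cdots t_r=0$ and the period is
\begin{equation}\label{eqchart}
\textstyle\exp\left(\sum\ell_jN_j\right)\psi(u),\qquad \ell_j=\frac{1}{2\pi i}\log t_j .
\end{equation}
Here $\psi(u)$ parameterizes a slice in $Q\cap h^\perp$ to the orbits of $\exp(\sum\bC N_j)$.

\section{Log hyperk\"ahler varieties}\label{seclog}

\subsection{Semistable orbifolds}
Let $I=I_1\sqcup\dots\sqcup I_r$ be a partition of a finite set. Define $\bC^I\to\bC^r$ by $t_j=\prod_{i\in I_j}z_i$, and let $T\subset(\bC^*)^I$ be the subtorus preserving this map.

\begin{definition}\label{defss}
Let $S$ be a complex space with a map $t:S\to\bC^r$. A \textbf{semistable orbifold} over $(S,t)$ is a quotient $X=[\hX/T]$, where $\hX$ is a complex space with a proper $T$-action and a smooth equivariant morphism
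$$z:\hX\to S\times_{\bC^r}\bC^I .$$
We require that $|X|=\hX/T$ be proper over $S$, and that the stabilizer be trivial at the general point of every stratum of every fiber.
\end{definition}

Near $s\in S$ the indices $j$ with $t_j(s)\ne0$ can be discarded, so we usually assume $t(s)=0$. The \emph{strata} of $X_s$ are then the connected components of the loci $\{z_i=0,\ i\in J\}$, where $J\subset I$ meets every $I_j$. At a point where exactly the $z_i$ with $i\in J$ vanish, a slice to the $T$-orbit gives an orbifold chart
\begin{equation}\label{eqlocal}
\Big\{\prod_{i\in J\cap I_j}z_i=t_j,\ \ 1\le j\le r\Big\}\subset S\times\bC^J\times\bC^d .
\end{equation}
The stabilizer $G\subset T$ is finite. It acts diagonally, and faithfully on $\bC^J$. The fibers over $(\bC^*)^r$ are compact manifolds.

Each $z_i$ is a section of a line bundle $\cL_i$ on $X$. These sections define a log structure for which $X\to S$ is log smooth and saturated. If $S$ is an fs log space and the $t_j$ are sections of its log structure, base change makes $X$ log smooth over $S$. We write $\Omega^p_{X/S}$ for the sheaf of relative \emph{logarithmic} forms. These are the $T$-invariant relative forms of the map $z$. The dual of $\Omega^1$ is denoted by $\Theta$.

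The Kato--Nakayama fiber of $X_s$ is
$$M=\Big\{(x,\theta)\in\hX_s\times(S^1)^I:\ z_i(x)=|z_i(x)|\theta_i,\ \prod_{i\in I_j}\theta_i=1\Big\}\Big/T,$$
with its projection $\rho:M\to|X_s|$. Here $T$ acts freely. The rounding theorem of Nakayama--Ogus \cite{NO}, applied in the charts \eqref{eqlocal}, shows that $X^{\log}\to S^{\log}$ is a proper topological submersion with manifold fibers, hence a fiber bundle. In particular $M$ is homeomorphic to every nearby smooth fiber.

\subsection{Log de Rham cohomology}
Put $A=\cO_{S,s}$ and $A[\ell]=A[\ell_1,\dots,\ell_r]$. Let $\cK^\bullet$ be the complex on $M$ obtained by pulling back $\Omega^\bullet_{X/S}$ and adjoining the logarithms of the $z_i$. The relative log Poincar\'e lemma \cite{Ka,IKN} says that $\cK^\bullet$ resolves the constant sheaf $A[\ell]$. One also has $R\rho_*\cK^p=\Omega^p_{X/S}[\ell]$. Both statements are local on the charts \eqref{eqlocal}, so they hold for orbifolds. For every compact analytic subset $K\subset|X_s|$ we obtain
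\begin{equation}\label{eqcompare}
\mathbb H^k(K,\Omega^\bullet_{X/S})\otimes_AA[\ell]\;\cong\;H^k(\rho^{-1}K,\bC)\otimes A[\ell],
\end{equation}
where the left side is the cohomology of germs along $K$. This is compatible with restriction, products and base change.

Take $K=|X_s|$. Then \eqref{eqcompare} shows that $H^k_{dR}(X/S)$ is free and that the monodromies are unipotent, with logarithms $N_j$. Each de Rham class is uniquely of the form $\exp(\sum\ell_jN_j)\psi$ with $\psi\in H^k(M,\bC)\otimes A$. We use $\psi$ to identify $H^k_{dR}(X/S)$ with $H^k(M,\bC)\otimes A$.

\begin{proposition}\label{prophodge}
Assume that $|X_s|$ is projective.
\begin{itemize}
\item[a)] Near $s$, the Hodge sheaves of $X/S$ are locally free and commute with base change, and the Hodge--de Rham spectral sequence degenerates.
\item[b)] If $a$ is the class of a line bundle on $|X_s|$, then $aH^k_{dR}(X_s)\cap F^{p+1}=aF^pH^k_{dR}(X_s)$.
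\end{itemize}
\end{proposition}
\begin{proof}
By GAGA, $X_s$ is algebraic. The quotients of the charts \eqref{eqlocal} by $G$ are toric. So $|X_s|$ is a proper log toroidal family over a log point in the sense of \cite{FFR}, and its reflexive log forms are the invariant forms on $X_s$. For such families the Hodge--de Rham spectral sequence degenerates \cite[Thm.~1.9]{FFR}. Since de Rham cohomology is free over every Artin quotient of $A$, Deligne's comparison of lengths \cite[\S\S3, 5]{De} gives a).

For b), let $\mathcal A$ be the line bundle. Apply the same degeneration theorem to $\bP(\cO\oplus\mathcal A)$, with its two sections added to the boundary. Its filtered de Rham complex is, up to shifts, the cone of cup product with $a$ on the filtered de Rham complex of $X_s$. Degeneration for the cone and for its two terms means that this map is strict on cohomology.
\end{proof}

\subsection{The objects}
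\begin{definition}\label{deflhk}
A \textbf{family of log hyperk\"ahler varieties} over an fs log space $S$ is a log orbifold $X\to S$ which, locally on $S$, is a semistable orbifold for some sections $t_1,\dots,t_r$ of the log structure, and whose fibers satisfy:
\begin{itemize}
\item[(1)] $|X_s|$ is projective;
\item[(2)] $M$ is connected and simply connected;
\item[(3)] $H^0(X_s,\Omega^2)$ is spanned by an everywhere nondegenerate form $\sigma$.
\end{itemize}
A \textbf{polarization} of $X_s$ is a semiample line bundle $\cL$ on $|X_s|$ which is big on every stratum, and such that $\cL\cdot C=0$ implies $\cL_i\cdot C=0$ for all $i$ and all curves $C$.
\end{definition}

For $r=0$ the fibers are projective hyperk\"ahler manifolds, and a polarization is a nef and big line bundle.

\begin{remark}
For $n=1$ all stabilizers are trivial. Indeed, a nontrivial stabilizer $G$ of $x\in\hX$ lies in the torus fixing $z(x)$. This torus acts symplectically on the surface $z^{-1}(z(x))$, and $G$ fixes the orbit of $x$ pointwise. A finite subgroup of $\mathrm{SL}_2$ fixing a vector is trivial, so $G$ fixes the whole stratum near $x$. This is excluded by Definition \ref{defss}.
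\end{remark}

\section{Deformations and the local Torelli theorem}\label{secdef}
Let $X_0$ be a log hyperk\"ahler variety, presented as a semistable orbifold over $0\in\bC^r$. We consider its deformations as a semistable orbifold over germs mapping to $(\bC^r,0)$. The first goal of the section is the following.

\begin{theorem}\label{thmdef}
There is a deformation $\cX\to(B,0)$ of $X_0$ which is formally universal and has projective hyperk\"ahler manifolds among its fibers. Let $Q\subset\bP H^2(M,\bC)$ be the quadric of their Beauville--Bogomolov form, and let $\psi$ be the class of the symplectic form. Then $F^1H^2_{dR}=\psi^\perp$, and $(t,\psi):B\to\bC^r\times Q$ is a local isomorphism.
\end{theorem}

\subsection{Unobstructedness}
By log smooth deformation theory, automorphisms, liftings and obstructions are governed by $H^i(X_0,\Theta)$ for $i=0,1,2$. Contraction with $\sigma$ identifies $\Theta$ with $\Omega^1$. Since $b_1(M)=0$, we get $H^0(\Theta)=0$, and the deformation functor is pro-representable. We show that it is smooth over $\bC^r$, using the familiar principle that obstructions annihilate de Rham cohomology.

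Let $A'\to A$ be an extension of Artin $\bC\{t\}$-algebras with kernel $\bC\epsilon$, and let $X_A$ be a deformation over $A$. Choose local liftings to $A'$ on an open cover, and isomorphisms $\phi_{ij}$ on the overlaps. Then $\phi_{ij}\phi_{jk}=(1+\epsilon v_{ijk})\phi_{ik}$, and $[v]\in H^2(\Theta)$ is the obstruction.

Consider \v Cech cochains $c$ such that $c_{i_0\dots i_k}$ is a form on the lifting with index $i_0$. Let $\delta$ be the \v Cech differential, with $\phi_{i_0i_1}$ applied to its first term. Let $(\iota c)_{i_0\dots i_{k+2}}$ be the contraction of $c_{i_2\dots i_{k+2}}$ with $v_{i_0i_1i_2}$. Cartan's formula gives $\delta^2=\epsilon(d\iota+\iota d)$, and $\epsilon\iota$ commutes with $\delta$ because $v$ is a cocycle. Hence the operator
$$\mathsf D=\delta+(-1)^k(d-\epsilon\iota)\qquad\text{(on $k$-cochains)}$$
has square zero. The resulting complex is an extension of the \v Cech--de Rham complex of $X_A$ by that of $X_0$. Let $\partial:H^2_{dR}(X_A)\to H^3_{dR}(X_0)$ be the connecting map.

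We claim that $\partial=0$. Make the same construction on $M$ with $\cK^\bullet$, passing to the limit over open covers. There every class over $A$ is represented by a cocycle with values in the constants $A[\ell]$. A $\bC$-linear section of $A'\to A$ lifts it to a cocycle with values in $A'[\ell]$, which is killed by $\mathsf D$. So the connecting map vanishes on $M$. By \eqref{eqcompare}, $H^3_{dR}(X_0)$ injects into $\mathbb H^3(M,\cK^\bullet)$, and the claim follows.

By Proposition \ref{prophodge}, $\sigma$ extends to a closed form $\sigma_A$ on $X_A$. Applying $\mathsf D$ to local liftings of $\sigma_A$ gives a cocycle of $\Omega^{\ge1}_{X_0}$ that represents $\partial\sigma_A$. Its component in $\check C^2(\Omega^1)$ is $-\iota_v\sigma$. By degeneration, $\mathbb H^3(\Omega^{\ge1})$ injects into $H^3_{dR}(X_0)$. Thus $[\iota_v\sigma]=0$ in $H^2(\Omega^1)$, and so $[v]=0$.

\subsection{Convergence}\label{ssconv}
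We argue by approximation, as in \cite[App.~B]{RS}, after replacing the orbifold by a compact complex space. Choose a discrete cocompact torsion-free subgroup $L\subset T$, and put $X_0^\flat=\hX_0/L$. The covering $\hX_0\to X_0^\flat$ extends uniquely to any deformation. So a deformation of $X_0$ amounts to a flat deformation $X^\flat$ of $X_0^\flat$, a morphism $(T/L)\times X^\flat\to X^\flat$, and sections $z_i$ of certain flat line bundles. These must satisfy closed conditions: the morphism is an action, the $z_i$ are equivariant, and $\prod_{i\in I_j}z_i=t_j$. Smoothness of $z$ is then automatic by flatness.

The space $X_0^\flat$ has a versal deformation \cite{Gr}, and over it the additional data are parameterized by a finite dimensional germ, by the existence of relative Douady spaces \cite{Po}. Artin's theorem \cite{Ar} now gives an analytic deformation $\cX$ over $B=(\bC^r\times H^1(\Theta),0)$ which agrees to first order with the universal formal one. It is therefore formally universal. In the same way, two analytic deformations which are formally isomorphic are isomorphic.

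\subsection{Projective smoothing and periods}
Let $a\in H^2(|X_0|,\bZ)=H^2(|\cX|,\bZ)$ be an ample class. Let $B_a\subset B$ be the zero locus of its image $a^{0,2}$ in the Hodge sheaf $H^2(\cO)$. Over $B_a$ the class $a$ comes from a relatively ample line bundle. We claim that $B_a$ is smooth over $\bC^r$.

With $A'\to A$ as above, suppose that $a^{0,2}=0$ on $X_A$, and choose a lifting $X_{A'}$. There $a^{0,2}=\epsilon o$ with $o\in H^2(X_0,\cO)$, so that
$$a\cup\sigma_{A'}^n=\epsilon\,o\,\sigma^n\quad\text{in }H^2(\Omega^{2n})=F^{2n}H^{2n+2}_{dR}.$$
The class $a$ is monodromy invariant, so cup product with it is a constant linear map on $H^*(M,\bC)\otimes A'$. Hence $o\,\sigma^n\in aH^{2n}_{dR}(X_0)$. By Proposition \ref{prophodge}b), there is $\xi\in H^1(\Theta)$ with
$$o\,\sigma^n=a\cup\iota_\xi\sigma^n=\pm(\iota_\xi a)\sigma^n .$$
Changing the lifting by $\pm\epsilon\xi$ changes $o$ by $\pm\iota_\xi a$, so we can make $o=0$. This proves the claim.

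In particular $B_a$ has points over $(\bC^*)^r$. The fibers at these points are smooth, projective, simply connected and symplectic, with $h^{2,0}=1$. They are thus hyperk\"ahler, and Proposition \ref{prophodge} gives $h^2(\cO_{X_0})=1$ and $h^1(\Theta)=b_2-2=\dim Q$.

Since $\psi^{2n}=0$, the Fujiki relation shows that $\psi$ maps $B$ to $Q$. Since $\psi^nF^1=0$, formula \eqref{eqfujiki} gives $F^1\subset\psi^\perp$, and the ranks agree. Finally, the derivative of $\psi$ along $t=0$ is $\xi\mapsto\iota_\xi\sigma\in F^1/F^2$, which is injective. This completes the proof of Theorem \ref{thmdef}. \qed

\subsection{Polarized deformations}
Assume now that $X_0$ has a polarization $\cL$. In this subsection $h$ denotes its class. For all $\lambda\ge0$ we have $(h+\lambda a)^{2n}>0$, so $q(h+\lambda a)\neq0$, and hence $q(h)>0$. Put $B_h=\{\psi\perp h\}$, which is smooth over $\bC^r$. The family over $B_h$ need not be a projective morphism, so the following requires proof.

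\begin{proposition}\label{propopen}
For $b\in B_h$ near $0$, the fiber $\cX_b$ is a log hyperk\"ahler variety with a polarization of class $h$, and its period is a nilpotent orbit $\cN_b$.
\end{proposition}
\begin{proof}
Apply Schmid's nilpotent orbit theorem \cite{Sch} to the projective family over a section of $B_a\to\bC^r$. It shows that $\cN_0$ is a nilpotent orbit. By openness, so is $\cN_b$. Conditions (2) and (3) of Definition \ref{deflhk} are also open.

Restrict $\cX$ to $B_h$. There $h\in F^1$, so $\cL$ extends. The variety $|X_0|$ is semi-log-canonical with trivial canonical class, and $\cL$ is nef and big on all its strata. Hence $H^i(X_0,\cL^k)=0$ for $i,k>0$ by \cite[Thm.~1.10]{Fu}. It follows that $\cL$ is relatively semiample near $0$. It defines a bimeromorphic contraction $\pi:|\cX|\to\overline\cX$ with $\overline\cX$ projective over $B_h$ and $R^i\pi_*\cO=0$ for $i>0$. Strata specialize to unions of strata of the same dimension, so $\cL$ stays big on them.

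Each $\cL_i$ is numerically trivial on the fibers of $\pi$ over $0$. Its Chern class is therefore torsion near these fibers. As $R^1\pi_*\cO=0$, a power of $\cL_i$ is trivial locally over $\overline\cX$. So $\cL$ satisfies the last condition on a polarization. As $R^2\pi_*\cO=0$, the class $a$ is, locally over $\overline\cX$, the class of a $\pi$-ample line bundle.

It remains to prove that $|\cX_b|$ is projective. Let $C\subset|\cX_b|$ be a curve contracted by $\pi$. The $\cL_i$ are torsion near $C$, so a finite cover $C'$ of $C$ lifts to $\widehat\cX_b$. Being compact, it lies in a fiber of $z$. Choosing constant logarithms of the $z_i$ lifts $C'$ to $M$. For each such choice $\int_{C'}\sigma=0$, since $\sigma$ is a holomorphic $2$-form on that fiber. Thus the class $q$-dual to $[C']$ lies in $\Pic(\cN_b)$.

Let $w$ be the orthogonal projection of $a$ to $\Pic(\cN_b)$, which exists by Lemma \ref{lempic}. Then $w$ and $a$ have the same degree on every $C'$, and $w$ is invariant under the local monodromy at $b$. Choose a resolution $Y\to|\cX|$ which is projective over $\overline\cX$. By the local invariant cycle theorem (\cite[Cor.~6.2.9]{BBD}, \cite{Sa}), the pullback of $w$ to a general fiber of $Y$ extends to a class on $Y$ over a neighborhood of $b$. Push this class forward to $|\cX|$, which is a rational homology manifold. We obtain $\widetilde w\in H^2(|\cX_b|,\bQ)$ inducing $w$ on $M$.

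Since $w\in F^1$, the image of $\widetilde w$ in $H^2(\cX_b,\cO)$ vanishes. So a multiple of $\widetilde w$ is the class of a line bundle. On the fibers of $\pi$ this bundle is numerically a positive multiple of $a$, hence it is $\pi$-ample. Therefore $|\cX_b|$ is projective.
\end{proof}

\subsection{The moduli functor}
The smooth fibers over $B_h$ form a connected family of hyperk\"ahler manifolds. A \emph{marking} of $X_0$ is an isometry $H^2(M,\bZ)\cong\Lambda$ which makes these fibers members of $\fM$ and takes the class of a polarization to a positive multiple of the fixed vector $h$.

\begin{definition}\label{deffunctor}
An object of $\cM_\Sigma(S)$ is a family of log hyperk\"ahler varieties over $S$ with a locally constant $\Gamma$-orbit of markings over $S^{\log}$. We require that $q(h,\sigma)=0$ identically on $S$, and that each local monodromy cone lie in a cone of $\Sigma$.
\end{definition}

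By \eqref{eqcompare} and Propositions \ref{prophodge} and \ref{propopen}, the complement of $h$ in $H^2$ is a polarized log Hodge structure. Theorem \ref{thmku} gives the period map $p$.

\begin{proof}[Proof of part i) of the Main Theorem]
Choose a presentation of $X_s$ as a semistable orbifold, and lift its parameters $t_j$ to the log structure of $S$. The local system on $S^{\log}$ near $s$ is determined by its restriction over $s$. So a morphism extending $p(X_s)$ is given by a period $\exp(\sum\ell_jN_j)\psi_S$, where $\psi_S:S\to Q\cap h^\perp$. The pair $(t,\psi_S)$ is a map to $B_h$, and the pullback of $\cX$ is the required extension.

Conversely, let $X$ be any extension. The $z_i$ define sections of the characteristic monoid along $X_s$, and these extend to a neighborhood. With the chosen $t_j$, they extend the presentation of $X_s$ to one of $X$. The formal classifying map to $B$ is determined by $(t,\psi_S)$. So two extensions with the same period are formally isomorphic, and hence isomorphic by \S\ref{ssconv}. The isomorphism is unique because $H^0(\Theta)=0$.
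\end{proof}

\section{A smoothness criterion via vanishing cycles}\label{secsmooth}
Let $(\Delta,0)$ be a germ of a smooth algebraic curve with parameter $\tau$, and let $W\to\Delta$ be flat and quasi-projective. We assume that:
\begin{itemize}
\item over $\Delta\setminus0$, $W$ is a smooth projective family of hyperk\"ahler manifolds with unipotent monodromy;
\item $W_0$ has Gorenstein canonical singularities (it need not be compact);
\item if $\sigma$ generates the canonical extension of $H^{2,0}$, then $\sigma^n$ generates $\omega_{W/\Delta}$.
\end{itemize}
For $x\in W_0$, let $\Phi_x$ be the Milnor fiber. Let $\Van_x$ be the image of $H_2(\Phi_x,\bQ)$ in $H_2(W_\tau,\bQ)$, which we identify with $H^2(W_\tau,\bQ)$ by $q$.

\begin{theorem}\label{thmsmooth}
With these assumptions:
\begin{itemize}
\item[a)] $\Van_x$ is orthogonal to the line $F^2$ of the limit mixed Hodge structure;
\item[b)] if $\Van_x=0$, then $W_0$ is smooth at $x$.
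\end{itemize}
\end{theorem}
\begin{proof}
The hypotheses and conclusions are unaffected by extracting a root of $\tau$. We may thus assume that a projective compactification $\overline W$ of $W$ over $\Delta$ has a projective semistable resolution $g:Y\to\overline W$, which is an isomorphism for $\tau\ne0$. By Elkik's theorem \cite{El}, $W$ has rational singularities.

a) Let $\Psi$ be the perverse sheaf of nearby cycles on $W_0$, so that $\mathcal H^{k-2n}(\Psi)_x=H^k(\Phi_x,\bQ)$. It underlies a mixed Hodge module \cite{Sa} and has unipotent monodromy, with logarithm $N$. The kernel of $N$ is $IC_W|_{W_0}[-1]$.

Outside a subset of codimension $3$, the singularities of $W_0$ are transversally du Val. A family of du Val singularities has a simultaneous resolution after base change, so $N=0$ there. The perverse sheaf $\operatorname{im}N$ is thus supported in dimension at most $2n-3$, and it has no cohomology sheaves in degrees at most $2-2n$. Hence
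$$H^2(\Phi_x,\bQ)\cong\mathcal H^{1-2n}(IC_W)_x .$$
By the decomposition theorem, the right side is a direct summand of the mixed Hodge structure $H^2(g^{-1}(x),\bQ)$. The latter is spanned by Chern classes, because $R^2g_*\cO_Y$ vanishes at $x$. So $H^2(\Phi_x)$ is of type $(1,1)$. The restriction $H^2_{\lim}\to H^2(\Phi_x)$ is a morphism of mixed Hodge structures, and therefore kills $F^2$. This is a).

b) The form $\sigma$ is a global section of the sheaf of log forms $\Omega^2_{Y/\Delta}$. Apply \eqref{eqcompare} to $Y$, with $K=Y_0$ and with $K=g^{-1}(x)$. In the second case $\rho^{-1}K$ has the cohomology of $\Phi_x$. By assumption $H^2(W_\tau,\bC)\to H^2(\Phi_x,\bC)$ is zero, so the class of $\sigma$ in $(R^2g_*\Omega^\bullet_{Y/\Delta})_x$ vanishes. Since $(R^1g_*\cO_Y)_x=0$, the hypercohomology spectral sequence gives
$$\sigma=d\alpha,\qquad\alpha\in(g_*\Omega^1_{Y/\Delta})_x .$$

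Let $U$ be a small Stein neighborhood of $x$, and let $U'\subset U$ be the locus where $W\to\Delta$ is smooth. By Hartogs' theorem, $\alpha$ and $\sigma$ are holomorphic relative forms on $U'$, and $\sigma$ is nondegenerate there. The space $U$ is Cohen--Macaulay and $U\setminus U'$ has codimension at least $3$, so $H^1(U',\cO)=0$. Hence $\alpha$ lifts to an absolute $1$-form $\widetilde\alpha$ on $U'$.

We finish with Moser's argument. The form $d\widetilde\alpha$ is nondegenerate on the fibers, so its kernel is spanned by a unique vector field $\xi$ with $\xi(\tau)=1$. By normality $\xi$ extends to $U$. Its flow identifies the germ $(W_0,x)$ with a germ of $W_\tau$ for small $\tau\neq0$. That germ is smooth.
\end{proof}

\section{Construction of the boundary objects}\label{secexist}
In this section we prove part ii) of the Main Theorem. Call an open subset of $\oF^\Sigma$ \emph{good} if, locally on it, some Kummer cover is the period map of a family. The preimage of a good subset under a refinement is good. The inverse limit of the spaces $\oF^\Sigma$ is compact. So it suffices to prove the following, and then take a common refinement of finitely many fans.

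\begin{theorem}\label{thmexist}
For every point $\zeta\in\varprojlim\oF^\Sigma$, the image of $\zeta$ in some $\oF^\Sigma$ has a good neighborhood.
\end{theorem}

\subsection{Reduction to a slice}
Choose a smooth projective fan which minimizes the number $r$ of boundary branches through the image of $\zeta$. Use the coordinates \eqref{eqchart} centered at this image. If $r=0$, Theorem \ref{thmclassical} and part i) give the result, so let $r>0$.

By minimality, in every refinement $\zeta$ is the closed point of the toric chart of an $r$-dimensional cone, with $u=0$. It thus defines a total order on the group of monomials in $t$, the positive ones being those that vanish at $\zeta$ in some refinement. A \emph{substitution} is a change of variables $t_j=\prod_k s_k^{a_{jk}}$, where $(a_{jk})$ is a nonsingular matrix of nonnegative integers and all $s_k$ are positive for the induced order. After a substitution we rename the $s_k$ as $t_k$. We use two facts.
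\begin{itemize}
\item[($\alpha$)] A nonzero ideal of $\bC\{t\}$ becomes generated by one monomial after a substitution. Indeed, by Dickson's lemma the monomials occurring in its elements are multiples of finitely many of them. A suitable substitution makes the smallest of these divide the others.
\item[($\beta$)] A projective alteration of a smooth germ with coordinates $t$ acquires a section after a substitution. Indeed, by ($\alpha$) it becomes finite \'etale off the boundary, so it has a meromorphic section after extracting roots of the $t_j$. A second use of ($\alpha$) makes this section regular.
\end{itemize}

Let $\cN=\exp(\sum\bC N_j)\psi(0)$ and $P=\Pic(\cN)$. Substitutions change neither $\cN$ nor $P$. By Lemma \ref{lempic}, $Q\cap P^\perp$ is a smooth quadric preserved by $\exp(\sum\bC N_j)$. So the locus $\{(t,u):\psi(u)\perp P\}$ is smooth over $\bC^r$. It is a branch of the closure of a Shimura subvariety, hence algebraic. Cutting it by hypersurfaces, we get a smooth algebraic germ $(S,0)$ of dimension $r$ mapping into it, on which equations of the boundary branches are \'etale coordinates. We again call these coordinates $t_j$, and we freely replace $S$ by affine \'etale neighborhoods of $0$.

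It is enough to construct, after a substitution, a family over $(S,0)$ with the given periods. Indeed, by part i) its central fiber then extends over the whole germ with coordinates $(t,u)$. Take a fan in which the cone of the substitution is a union of cones. A Kummer cover of a neighborhood of the image of $\zeta$ maps to that germ, and we pull the family back.

\subsection{A minimal model over the slice}
The rational Picard lattice of the period of a very general point of $S$ is $P$. By Theorem \ref{thmclassical}, this period comes from a projective member of $\fM$ on which $h$ is nef. Embed this manifold by an ample class. The period map from its Hilbert scheme to the modular variety of that class is algebraic by Borel's theorem, and open by local Torelli. So over a finite extension of $\bC(S)$ there is a smooth projective variety $X_\eta$ with the given periods, marked in $\fM$, on which $h$ is nef. Enlarging the field, we may assume that $P$ is spanned by line bundles on $X_\eta$.

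\begin{proposition}\label{propmmp}
After a substitution, $X_\eta$ has a projective model $X\to S$ with the following properties.
\begin{itemize}
\item[a)] Each divisor $\operatorname{div}(t_j)=\sum_{i\in I_j}V_i$ is reduced, and the sets $I_j$ are disjoint. With $V=\sum V_i$, the pair $(X,V)$ is $\bQ$-factorial and dlt.
\item[b)] If $\sigma$ generates the canonical extension of $H^{2,0}$, then $\sigma^n\wedge\bigwedge_j d\log t_j$ trivializes $K_X+V$.
\item[c)] There is a relatively semiample $\bQ$-divisor $H$ of class $h$, which is big on every stratum of $V$ over $0$, and such that $H\cdot C=0$ implies $V_i\cdot C=0$ for all $i$ and all curves $C$ over $0$.
\end{itemize}
\end{proposition}
\begin{proof}
After an alteration of the base, $X_\eta$ has a projective semistable model \cite[\S4]{ALT}, and the smooth generic fiber need not be modified \cite{ATW}. By ($\alpha$) and ($\beta$), after a substitution we can pull it back to a projective toroidal family $Y\to S$.

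Since $h$ is big, we can write $h=H_1+H_2$ on $X_\eta$. Here $H_1$ is the restriction of an ample $\bQ$-divisor on $Y$ and $H_2$ is effective. Subdivide $Y$ according to the Newton polyhedra of $H_2$ at the generic points of the boundary strata. Then the closure of $H_2$ contains no stratum, and this persists under further toroidal operations. By the polyhedral semistable reduction theorem \cite[Thm.~2.7]{ALT}, a further substitution and a projective subdivision make $Y\to S$ semistable, with simple normal crossing boundary $V_Y$. The class $H_1$ still extends to an ample class on $Y$.

The form $\sigma$ is a section of $\Omega^2_{Y/S}$. By \eqref{eqfujiki} we have $\psi(0)^n\ne0$, so $\sigma^n$ does not vanish identically on any fiber near $0$. Its divisor $E\sim K_Y+V_Y$ is thus effective and vertical, and it omits a component over each divisor $t_j=0$. In other words, $E$ is very exceptional over $S$. By \cite[Thm.~1.8]{Bi}, a minimal model program for $(Y,V_Y)$ over $S$ contracts $E$ and terminates. The result $X'$ satisfies a) and b). As with any dlt minimal model program, $Y\dashrightarrow X'$ is an isomorphism at the generic points of the strata of $X'$.

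Let $H$ be the transform of $H_1'+H_2$, where $H_1'$ is a general effective $\bQ$-divisor in an ample class $H_1+\sum\epsilon_iV_i$ on $Y$. Then $H$ is big and contains no stratum, so $(X',V+\epsilon H)$ is dlt for small $\epsilon$. Since $V$ is principal, we can lower its coefficients and apply \cite{BCHM}. We get a minimal model $X$ on which $H$ is semiample. It satisfies a) and b), and its generic fiber is $X_\eta$ because $h$ is nef there.

Large multiples of $H_1'+H_2$ embed a neighborhood of the generic point of each stratum of $Y$. So $H$ is big on the strata of $X$. Finally, only finitely many models occur as the $\epsilon_i$ vary near $0$ \cite[Thm.~E]{BCHM}. For general rational $\epsilon_i$, all small perturbations of $H$ by the $V_i$ are therefore nef on the same $X$. This gives the last assertion of c).
\end{proof}

\subsection{The model is a semistable orbifold}\label{ssflat}
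The character lattice of $T$ is $\bZ^I/\bZ^r$. Using $t_j$ to trivialize $\sum_{i\in I_j}V_i$, put
$$\hX=\operatorname{Spec}_X\bigoplus_{m\in\bZ^I/\bZ^r}\cO_X\Big(\sum m_iV_i\Big).$$
The $V_i$ are $\bQ$-Cartier, so $T$ acts properly on $\hX$ with quotient $X$. The canonical sections of the $\cO_X(V_i)$ give an equivariant map $z:\hX\to S\times_{\bC^r}\bC^I$.

\begin{proposition}
The map $z$ is smooth at every point $x$ over $0\in S$.
\end{proposition}
\begin{proof}
Locally over $X$, the space $\hX$ is a finite cover, \'etale in codimension one, of the product of $X$ with a torus. So $(\hX,\sum\{z_i=0\})$ is dlt with trivial log canonical divisor, and $\hX$ is Gorenstein.

Let $J=\{i:z_i(x)=0\}$. Consider the locus where exactly the $z_i$ with $i\in J$ vanish. By the structure of dlt pairs \cite[Thms.~4.16, 4.19]{Ko}, it has codimension $|J|$ and is normal and klt. It is a reduced scheme, being Cohen--Macaulay and generically reduced. Since $J$ meets every $I_j$, the torus $T$ acts transitively on its image under $z$. Hence the fiber $z^{-1}(z(x))$ is Gorenstein canonical of dimension $2n$, and $z$ is flat along it.

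Define an arc $\Delta$ in the target of $z$ by $z_i=c_i\tau$ for $i\in J$ and $z_i=z_i(x)$ for $i\notin J$, with very general constants $c_i$. Along it $t_j=c_j'\tau^{m_j}$, with $m_j>0$ and $c'_j$ very general. Let $W$ be the pullback of $\hX$ to $\Delta$. Then $W_0=z^{-1}(z(x))$, and $W_\tau=X_{t(\tau)}$ is a smooth projective hyperk\"ahler manifold for small $\tau\neq0$. By Proposition \ref{propmmp}b), $\sigma^n$ generates the relative dualizing sheaf of $z$, and hence that of $W$. So Theorem \ref{thmsmooth} applies.

The limit Hodge line of $W$ is $\exp\big(\sum\frac{\log c_j'}{2\pi i}N_j\big)\psi(0)$, a very general point of $\cN$. By Theorem \ref{thmsmooth}a) and Lemma \ref{lempic},
$$\Van_x\subset P .$$
On the other hand, every class of $P$ extends to a $\bQ$-Cartier divisor on $X$. The Milnor fiber $\Phi_x$ maps into a small neighborhood of a point of $X$, on which a multiple of this divisor is trivial. Therefore
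$$\Van_x\subset P^\perp .$$
Since $P$ is nondegenerate, $\Van_x=0$. By Theorem \ref{thmsmooth}b), the fiber of the flat map $z$ is smooth at $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmexist}]
The $V_i$ are Cartier at the generic points of the strata, so $[\hX/T]$ is a semistable orbifold near $0$. The form $\sigma$ is a log form in codimension one, hence everywhere. It is nondegenerate by Proposition \ref{propmmp}b). The central fiber is projective, $M$ is homeomorphic to a hyperk\"ahler manifold, and $h^0(\Omega^2)=1$ by Proposition \ref{prophodge}. By Proposition \ref{propmmp}c), a multiple of $H$ is a polarization. We have thus constructed the required family over $(S,0)$.
\end{proof}

\section{Comparison of the moduli functor with $\oF^\Sigma$}\label{seccompare}
It remains to describe the fibers of the period map. We call a point of $\cF$ \emph{generic} if its Picard lattice has rank one. There a nef and big class is ample, so by Theorem \ref{thmclassical} a generic point is the period of exactly one manifold with level structure.

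\subsection{Inseparable objects}
\begin{proof}[Proof of part iii) of the Main Theorem]
If two families over a disc become isomorphic over the punctured disc after a base change, their period maps coincide. So the central fibers have the same period.

Conversely, let $X_0$ and $X_0'$ have the same period. A map from the standard log point lifts to every refinement, so we may use the coordinates \eqref{eqchart}. Extend the common period to an arc
$$t_j=c_j\tau^{m_j}(1+b_j\tau),\qquad u=b'\tau ,$$
where $c_j$ and $m_j$ are prescribed and $(b_j,b')$ is very general. Then a very general point of the arc is generic. By part i), the arc is the period map of two families $X$ and $X'$ over a disc $\Delta$, extending $X_0$ and $X_0'$.

Let $\overline X$ and $\overline X'$ be their contractions from the proof of Proposition \ref{propopen}. They are projective over $\Delta$. The contractions are isomorphisms for very general $\tau$, hence for all small $\tau\ne0$. For very general $\tau$ there is an isomorphism $X_\tau\cong X'_\tau$ respecting the level structures. The graphs of these isomorphisms have a fixed Hilbert polynomial. They therefore lie in a part of the relative Hilbert scheme of $\overline X\times_\Delta\overline X'$ which is proper over $\Delta$.

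In this Hilbert scheme, the graphs of isomorphisms over $\tau\ne0$ form a Zariski open subset with discrete fibers. So some branch of a curve, finite over $\Delta$, contains a sequence of our graphs with $\tau\to0$. Its normalization gives a finite base change and a bimeromorphic map which is an isomorphism over the punctured disc. This isomorphism respects the level structures, by local constancy.
\end{proof}

\subsection{The coarse moduli space}
\begin{proof}[Proof of part iv) of the Main Theorem]
Let $\nu$ assign functorially to each object of $\cM_\Sigma(S)$ a holomorphic map $S\to Z$, where $Z$ is Hausdorff. Take a cover $U'\to U$ as in ii), which we may assume Galois. The resulting map $U'\to Z$ is Galois invariant at the points lying over generic points. These are dense, so the map descends to $U$. For the same reason, the local maps glue to a morphism $\bar\nu:\oF^\Sigma\to Z$, and no other morphism can factor $\nu$.

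Now let $X$ be a family over any fs log germ $S$, possibly non-reduced. Using a chart, embed $S$ strictly in a log smooth germ $S'$ so that the period map extends to a log smooth morphism $S'\to\oF^\Sigma$. By both assertions of part i), $X$ extends to a family $X'$ over $S'$ with this period map. The space $S'$ is reduced, and its points with trivial log structure and generic period are dense. Hence $\nu(X')=\bar\nu\circ p(X')$. Restricting to $S$ gives $\nu(X)=\bar\nu\circ p(X)$.
\end{proof}

\subsection{Kulikov models over arbitrary bases}
\begin{proof}[Proof of the Corollary]
Choose $\fM$, $h$ and $\Gamma$ according to a marked fiber and a relatively ample class. Locally on $S$, after a Kummer cover, $X^\circ$ has unipotent monodromy and a $\Gamma$-level structure. By \cite{Sch}, its variation of Hodge structure extends to a polarized log Hodge structure. Subdivide so that the monodromy cones lie in cones of $\Sigma_0$. By part ii), after local Kummer covers we obtain a family $X$ with the same periods as $X^\circ$.

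Over the complement of the boundary, consider the isomorphisms between the fibers of $X^\circ$ and of $X$ which respect the level structures. They exist at every point by Theorem \ref{thmclassical}. They form a space which is \'etale over the base by local Torelli, and finite by the Matsusaka--Mumford theorem. A further Kummer cover gives it a section.
\end{proof}

\begin{remark}\label{remfine}
Part ii) can fail for coarse fans. For $K3$ surfaces, suppose that the interior of a maximal cone of $\Sigma$ meets the hyperplane of a $(-2)$-vector $\alpha\in h^\perp$. At the corresponding point of $\oF^\Sigma$ we have $\Pic(\cN)=\bQ h$. If this point had a good neighborhood, an ample class on the central fiber would be a multiple of $h$. Then $h$ would be ample on all nearby smooth fibers. But the closure of the divisor of periods orthogonal to $\alpha$ passes through this point, and $h$ is not ample along that divisor.
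\end{remark}

\end{document}
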